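\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\E}{\mathsf E}
\newcommand{\F}{\mathsf F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ess}{\mathrm{ess}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
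\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\allowdisplaybreaks

\title{Martin functions and the density of states in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the potential theory behind Stahl--Totik regularity to continuum Schr\"odinger operators on $\bbR^d$. The main result is a sharp lower bound for the integral of a Martin function against the density of states, which takes the place of the one-dimensional Thouless formula. It implies, in every dimension, that the essential spectrum has positive capacity, obeys the Akhiezer--Levin condition, and has renormalized Robin constant at most the mean of the potential. For bounded real potentials in dimensions $d\le4$, we prove that the density of states vanishes on every set of zero logarithmic capacity. For $d\ge5$, such a set carries at most a fraction $O(\lambda^{-2})$ of the states below energy $\lambda$. Apart from the result for $d=4$, the theory allows matrix-valued potentials, and it applies to Dirac operators with a variable mass.
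\end{abstract}

\maketitle

\section{Introduction}

This paper is about Schr\"odinger operators
\[
H_V=-\Delta+V\qquad\text{on }L^2(\bbR^d,\bbC^r)
\]
in an arbitrary dimension $d$. The potential takes values in the Hermitian $r\times r$ matrices. The scalar case $r=1$ is the main one; matrices are allowed so that squares of Dirac operators are included. Our standing assumption is
\begin{equation}\label{standing}
V\in L^1_{\mathrm{loc}}(\bbR^d),\qquad V\ge0,
\end{equation}
and $H_V$ is defined by its quadratic form. Potentials which are bounded below are covered by a shift in energy.

In one dimension, spectral theory is closely tied to logarithmic potential theory. For orthogonal polynomials this is the theory of Stahl and Totik \cite{ST,Simon07}. Eichinger--Luki\'c \cite{EL} built a continuum version on the Martin function of the essential spectrum, and Eichinger--Gwaltney--Luki\'c \cite{EGL} did so for Dirac operators. These papers show that the essential spectrum is always thick in the sense of potential theory, and they bound its size from below by an average of the coefficients. For ergodic operators, the Thouless formula gives a local statement as well: the density of states vanishes on polar sets, that is, sets of zero logarithmic capacity, and it is log-H\"older continuous \cite{JM,CS1}. Craig and Simon \cite{CS2} carried this argument to the lattice $\bbZ^d$ by approximating with strips.

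All of this rests on transfer matrices, which partial differential operators do not have, and much less is known on $\bbR^d$. The spectrum can have zero Hausdorff dimension for every $d$ \cite{DFG}. Whether the density of states can have atoms is Problem 14 on Simon's list \cite{Simon00}. Bourgain and Klein \cite{BK} used quantitative unique continuation to show that it cannot if $V$ is bounded and $d\le3$: an interval of length $\epsilon$ has mass $O(\lvert\log\epsilon\rvert^{-1/4})$ for $d=2$ and $O(\lvert\log\epsilon\rvert^{-1/8})$ for $d=3$. Klein and Tsang \cite{KT} extended this to certain singular potentials. Such bounds still allow the whole spectrum to be polar. Our aim is to supply the missing potential theory. The proofs use neither transfer matrices nor unique continuation.

For an open cube $Q$ with sides parallel to the axes, let $H_Q$ be the Dirichlet restriction of $H_V$ to $Q$, and set
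\[
N_Q=\frac1{|Q|}\sum_{j}\delta_{\lambda_j(H_Q)},\qquad v_Q=\frac1{r|Q|}\int_Q\tr V.
\]
By \eqref{standing}, $N_Q([0,\lambda])\le C\lambda^{d/2}$, so these measures are precompact in the topology dual to $C_c(\bbR)$.

\begin{definition}
A measure $N$ is a \emph{density of states of $H_V$ with mean $v$} if there are cubes $Q_n$ of side $L_n\to\infty$ such that $N_{Q_n}\to N$ and $v_{Q_n}\to v<\infty$.
\end{definition}

For an ergodic potential, the usual density of states is almost surely of this form, and $v$ is the expectation of $\frac1r\tr V$. We will not assume ergodicity in the theorems.

Let $\F\subset\bbR$ be closed, nonpolar, bounded below and unbounded above. Up to a constant factor, there is exactly one positive harmonic function $M_\F$ on $\bbC\setminus\F$ which is bounded on bounded sets and tends to zero quasi-everywhere on $\F$ (see \cite{EL}). This is the Martin function. We call $\F$ \emph{admissible} if $M_\F$ can be normalized so that, for some $a_\F\in\bbR$,
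\begin{equation}\label{expansion}
M_\F(z)=\Re\left(\sqrt{-z}+\frac{a_\F}{2\sqrt{-z}}\right)+o(|z|^{-1/2})
\end{equation}
as $z\to\infty$ in every sector $\delta\le\arg z\le2\pi-\delta$, $\delta>0$. The first term expresses the Akhiezer--Levin condition, and $a_\F$ is the renormalized Robin constant of \cite{EL}. It decreases as $\F$ grows, and $a_{[\Lambda,\infty)}=\Lambda$. Our main result compares the density of states with an arbitrary admissible set:

\begin{theorem}\label{thmMain}
Let $N$ be a density of states of $H_V$ with mean $v$. For every admissible set $\F$,
\begin{equation}\label{main}
\int_{\bbR\setminus\F}M_\F\,dN\ \ge\ r\,c_d\,(a_\F-v)_+^{\frac{d+1}2},\qquad c_d=\int_{\bbR^d}(1-|\xi|^2)_+^{1/2}\frac{d\xi}{(2\pi)^d}.
\end{equation}
\end{theorem}

The constant is optimal, since equality holds when $V=vI$ and $\F$ is a half-line. For a half-line, \eqref{main} is a reverse Lieb--Thirring inequality of the kind known in one dimension \cite{GGM,Schmincke,HLW}. Its strength comes from the freedom to choose $\F$. The left side ignores all states in $\F$, while the right side sees $\F$ only through potential theory.

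If $\F$ contains the spectrum, the left side vanishes. This extends the thickness theorem and the universal inequality of \cite{EL} to all dimensions:

\begin{theorem}\label{thmThick}
Let $N$ be a density of states of $H_V$ with mean $v$, and let $\E=\sigma_\ess(H_V)$. Then $\supp N$ and $\E$ are admissible, and
\[
a_\E\le a_{\supp N}\le v.
\]
\end{theorem}

Thus $a_\E\le\liminf v_{Q_n}$ for any sequence of cubes with sides tending to $\infty$, provided the right side is finite. Two consequences can be stated without Martin functions:

\begin{corollary}\label{corGaps}
In the setting of Theorem~\ref{thmThick}, the set $\E\cap(-\infty,\lambda]$ has positive capacity for every $\lambda>v$. If $E_0=\min\E$ and $(\alpha_j,\beta_j)$ are the bounded gaps of $\E$, then
\[
\sum_j\Big(\sqrt{\beta_j-E_0}-\sqrt{\alpha_j-E_0}\Big)^2\le2(v-E_0).
\]
\end{corollary}

The opposite choice is to let $\F$ be the union of a half-line and a small set. This leads to our second main result.

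\begin{theorem}\label{thmPolar}
Let $V$ be bounded. Assume that $d\le3$, or that $d=4$ and $r=1$. Then every density of states $N$ of $H_V$ obeys $N(X)=0$ for every polar Borel set $X$.
\end{theorem}

The special case where $X$ is a point is continuity of the integrated density of states, and for $d=4$ even this case is outside the range of \cite{BK}. The full statement shows that the spectrum of an ergodic operator is nowhere polar, and that the modulus of continuity of Craig and Simon is valid at almost every energy:

\begin{corollary}\label{corLocal}
In the setting of Theorem~\ref{thmPolar}, an open interval which meets $\supp N$ meets it in a set of positive capacity. Moreover, for $N$-a.e.\ $\lambda$,
\[
\lim_{\epsilon\downarrow0}N([\lambda-\epsilon,\lambda+\epsilon])\log\frac1\epsilon=0.
\]
\end{corollary}

Below dimension four there is a quantitative version, which needs only a moment of $V$.

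\begin{theorem}\label{thmQuant}
Let $1\le p\le2$ and $p>d/2$. Let $N$ be a density of states obtained along cubes with $|Q_n|^{-1}\int_{Q_n}\tr V^p\le C_0$. For every compact $K\subset[0,\lambda_0]$ with $\capa K<1/2$,
\[
N(K)\le C\left(\log\frac1{\capa K}\right)^{-\left(1-\frac d{2p}\right)},
\]
where $C$ depends only on $d,r,p,C_0,\lambda_0$.
\end{theorem}

For $p=2$ the exponents are $1/2$ for $d=2$ and $1/4$ for $d=3$. These are twice the exponents of \cite{BK}, and the estimate holds for all compact sets rather than for intervals. In higher dimensions we do not prove that polar sets carry no mass, but we show that they carry very little:

\begin{theorem}\label{thmAllDim}
Let $N$ be a density of states with mean $v$, obtained along cubes $Q_n$, and let $X$ be a polar Borel set. For all $t>0$,
\begin{equation}\label{heat}
\int_Xe^{-t\lambda}\,dN(\lambda)\le\frac{\delta(t)}{(4\pi t)^{d/2}},\qquad\delta(t)=\liminf_{n\to\infty}\frac1{|Q_n|}\int_{Q_n}\tr\big(e^{-tV}-e^{-tv}I\big).
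\end{equation}
In particular, for all $\lambda>0$,
\begin{equation}\label{polarcount}
N(X\cap[0,\lambda])\le\frac{e\,\lambda^{d/2-2}}{2(4\pi)^{d/2}}\,\liminf_{n\to\infty}\frac1{|Q_n|}\int_{Q_n}\tr(V-vI)^2.
\end{equation}
\end{theorem}

For comparison, $N([0,\lambda])$ is of order $\lambda^{d/2}$ for large $\lambda$. Since countable sets are polar, \eqref{polarcount} bounds the sum of all jumps of the integrated density of states below $\lambda$.

We turn to Dirac operators. Let $\gamma_1,\dots,\gamma_d$ be Hermitian $r\times r$ matrices with $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}I$. Let $\Phi(x)$ be Hermitian and anticommute with every $\gamma_j$, and set
\[
\cD_\Phi=-i\sum_j\gamma_j\partial_j+\Phi.
\]
For $d=1$, $r=2$, this is the Zakharov--Shabat expression studied in \cite{EGL}. For $d=2,3$ it includes the Dirac operator with a position-dependent mass.

\begin{corollary}\label{corDirac}
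Let $\Phi$ be bounded and Lipschitz, and let $\E=\sigma_\ess(\cD_\Phi)\cup(-\sigma_\ess(\cD_\Phi))$. Then $\E$ is nonpolar, its symmetric Martin function has the expansion $\Im(z-\frac{b_\E}{2z})+o(|z|^{-1})$ as $z\to\infty$ nontangentially in the upper half-plane, and
\[
b_\E\le\liminf_{|Q|\to\infty}\frac1{r|Q|}\int_Q\tr\Phi^2.
\]
If $d\le3$, every density of states of $\cD_\Phi^2$ vanishes on polar sets.
\end{corollary}

Here is the idea of the proof. We regard a cube as a one-dimensional scatterer with many channels, in the spirit of Laptev--Weidl \cite{LW}, and attach leads in which all channels open at the same energy. We then study a principal minor of the transmission matrix. Its poles are at the eigenvalues, it is bounded by $1$ on the continuous spectrum, and its behavior at infinity involves only the mean of $V$. As in the Faddeev--Zakharov trace formula and its matrix version \cite{LW,HLW}, this yields a sum rule, which here limits the number of zeros of the minor. Trace inequalities for a single channel were used by Laptev--Naboko--Safronov \cite{LNS} to study absolutely continuous spectrum. The new step is to combine the sum rule with the fact that the minor is at most exponential in the volume. Many poles can crowd into a set of small capacity only if they are screened by zeros, and there are not enough zeros. In dimension four the sum rule falls just short, and we have to locate the zeros. For this we use a Green function of Faddeev type \cite{Faddeev}, related to the complex quasimomenta of Thomas \cite{Thomas}, and Fourier measures of the potential like those in \cite{EGL}.

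Section~\ref{secSchr} reduces the problem to one-dimensional systems, and Section~\ref{secMartin} collects the potential theory. Section~\ref{secTrans} proves the key finite-volume inequality. Section~\ref{secLimits} passes to the limit and proves all results except Corollary~\ref{corLocal} and the case $d=4$ of Theorem~\ref{thmPolar}, which are treated in Sections~\ref{secErgodic} and \ref{secFour}.

\section{Schr\"odinger operators on cubes}\label{secSchr}

For $\psi\in H^1(Q,\bbC^r)$ write $\mathfrak q[\psi]=\int_Q(|\nabla\psi|^2+\langle\psi,V\psi\rangle)$. The form domain of $H_Q$ consists of those $\psi\in H_0^1$ with $\mathfrak q[\psi]<\infty$. The set $C_c^\infty(Q,\bbC^r)$ is a form core. To see this, first multiply $\psi$ by $\min(1,t/|\psi|)$ with $t$ large, then approximate the bounded result by uniformly bounded test functions, using dominated convergence for the potential term.

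\begin{lemma}\label{lemCutoff}
Fix $\epsilon>0$. For every cube $Q$ of sufficiently large side $L$, there are a function $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$ and $|\nabla\chi|,|\Delta\chi|\le\epsilon$, and a subspace $\cZ\subset H^1(Q,\bbC^r)$ of codimension $O(L^{d-1})$, such that
\[
\|(1-\chi)\psi\|\le\epsilon\|\nabla\psi\|,\qquad\psi\in\cZ.
\]
\end{lemma}

\begin{proof}
We can take $\chi=1$ outside a boundary layer whose width does not depend on $L$. Divide $Q$ into congruent cubes with side in $[\epsilon,2\epsilon]$. Let $\cZ$ consist of the functions with zero mean on each small cube that meets the layer, and apply the Poincar\'e inequality.
\end{proof}

\begin{lemma}\label{lemSupport}
Every density of states obeys $\supp N\subset\sigma_\ess(H_V)$.
\end{lemma}

\begin{proof}
Let $\lambda\in\supp N$ and let $\epsilon$ be small. For large $n$, the spectral subspace of $H_{Q_n}$ for $(\lambda-\epsilon,\lambda+\epsilon)$ has dimension at least $cL_n^d$ with $c>0$, so the dimension of its intersection with $\cZ$ tends to infinity. For $\psi$ in this intersection, $\|\nabla\psi\|^2\le(\lambda+1)\|\psi\|^2$, and hence $\|\chi\psi\|\ge\frac12\|\psi\|$. Moreover, $\chi\psi$ is in the domain of $H_V$, and
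\[
(H_V-\lambda)\chi\psi=\chi(H_{Q_n}-\lambda)\psi-2\nabla\chi\cdot\nabla\psi-(\Delta\chi)\psi
\]
has norm at most $C_\lambda\epsilon\|\chi\psi\|$. Thus $\dist(\lambda,\sigma_\ess(H_V))\le C_\lambda\epsilon$.
\end{proof}

Now we attach leads. Fix $\Lambda>0$ and identify $Q$, up to a null set, with $(0,L)\times\bbT$, where $\bbT=(\bbR/L\bbZ)^{d-1}$. Denote the variables by $(x,y)$. Let $\cH\subset L^2(\bbT,\bbC^r)$ be the space of trigonometric polynomials with frequencies $p\in\frac{2\pi}L\bbZ^{d-1}$, $|p|\le p_{\max}$. For $0<x<L$, let $B(x)$ be the compression to $\cH$ of the form of
\[
-\Delta_y+V(x,\cdot)-\Lambda,
\]
and let $B(x)=0$ for other $x$. Then $B$ is integrable and Hermitian, and $B\ge-\Lambda$. We denote the negative eigenvalues of
\begin{equation}\label{defh}
h=-\frac{d^2}{dx^2}+B(x)\qquad\text{on }L^2(\bbR,\cH)
\end{equation}
by $-\kappa_1^2,\dots,-\kappa_J^2$, with $\kappa_j>0$, repeated according to multiplicity.

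\begin{lemma}\label{lemLeads}
Assume $N_{Q_n}\to N$. The cutoffs $p_{\max}\to\infty$ can be chosen so that, along the cubes $Q_n$, we have $J=O(L^d)$ and
\[
\frac1{L^d}\sum_{j=1}^J\phi(\kappa_j)\to\int_{[0,\Lambda)}\phi(\sqrt{\Lambda-\lambda})\,dN(\lambda)
\]
for every continuous function $\phi$ on $[0,\infty)$ with $\phi(0)=0$.
\end{lemma}

\begin{proof}
For $0\le\lambda<\Lambda$, let $J(\lambda)$ be the number of $j$ with $\Lambda-\kappa_j^2\le\lambda$. A linear combination $\psi$ of the corresponding eigenfunctions, viewed as a function on $\bbR\times\bbT$, obeys
\[
\mathfrak q[\psi]-\lambda\int_Q|\psi|^2+\int_{(\bbR\times\bbT)\setminus Q}\big(|\partial_x\psi|^2+(\Lambda-\lambda)|\psi|^2\big)\le0.
\]
So restriction to $Q$ is injective on these functions, and $\mathfrak q[\psi]\le\lambda\|\psi\|^2$ with the norm of $L^2(Q)$. If the restriction lies in $\cZ$, then $\mathfrak q[\chi\psi]^{1/2}\le(\sqrt\lambda+\epsilon)\|\psi\|$ and $\|\chi\psi\|\ge(1-\epsilon\sqrt\lambda)\|\psi\|$. For small $\epsilon$, the min-max principle gives, uniformly in $\lambda$,
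\[
J(\lambda)\le L^dN_Q([0,\lambda_\epsilon])+O(L^{d-1}),\qquad\lambda_\epsilon=\Big(\frac{\sqrt\lambda+\epsilon}{1-\epsilon\sqrt\lambda}\Big)^2.
\]
In particular, $J=O(L^d)$.

Conversely, the partial Fourier sums in $y$ of a function in $C_c^\infty(Q,\bbC^r)$ converge to it in $C^1$. They vanish for $x\notin(0,L)$, so the form of $h+\Lambda$ agrees with $\mathfrak q$ on them. Since $H_Q$ has finitely many eigenvalues below $\Lambda$, for large $p_{\max}$ the min-max principle gives $J(\lambda)\ge L^dN_Q([0,\lambda-1/L])$ for all $\lambda<\Lambda$. Hence $L^{-d}J(\lambda)\to N([0,\lambda])$ at every continuity point $\lambda<\Lambda$, which implies the claim.
\end{proof}

\section{The Martin function}\label{secMartin}

We use \cite{Ransford} as a general reference for potential theory. Admissibility is invariant under translations, and $a_{\F+c}=a_\F+c$. If $\F\subset[0,\infty)$, then $M_\F(z^2)$ is the symmetric Martin function of $\{t\in\bbR\mid t^2\in\F\}$ in the sense of \cite{EGL}. After this substitution, \cite[Lemmas 3.3 and 3.4]{EGL} give the following criterion. The set in it is automatically unbounded, since a positive harmonic function near $\infty$ grows at most logarithmically.

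\begin{lemma}[\cite{EL,EGL}]\label{lemCriterion}
Let $\F\subset[0,\infty)$ be closed. Suppose that $\psi$ is a positive harmonic function on $\bbC\setminus\F$ with $\psi(\bar z)=\psi(z)$ and $\psi(-k^2)=k+O(1/k)$ as $k\to+\infty$. Then $\F$ is admissible and $\Re\sqrt{-z}\le M_\F(z)\le\psi(z)$.
\end{lemma}

Consequently, if $\F$ is admissible and $\F'\supset\F$ is closed and bounded below, then $\F'$ is admissible and
\begin{equation}\label{monotone}
M_{\F'}\le M_\F,\qquad a_{\F'}\le a_\F.
\end{equation}
Let $\bbH=\{k\mid\Re k>0\}$. For admissible $\F\subset[0,\infty)$, the Herglotz representation and monotone convergence give a positive measure $\tau$ with
\begin{equation}\label{herglotz}
M_\F(-k^2)=\Re k+\int\frac{\Re k}{|k-it|^2}\,d\tau(t),\quad k\in\bbH,\qquad\tau(\bbR)=\frac{a_\F}2.
\end{equation}

A \emph{finite gap set} is a set $\F=K\cup[\Lambda,\infty)$, where $K\subset(-\infty,\Lambda)$ is a finite, possibly empty, union of nondegenerate compact intervals. If $\beta_0=\min\F$ and the gaps are $(\alpha_j,\beta_j)$, there is the classical formula
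\begin{equation}\label{finitegap}
M_\F(z)=\left|\Im\int_{\beta_0}^z\frac{\prod_j(\zeta-\zeta_j)\,d\zeta}{2\sqrt{(\zeta-\beta_0)\prod_j(\zeta-\alpha_j)(\zeta-\beta_j)}}\right|,
\end{equation}
where $\zeta_j\in(\alpha_j,\beta_j)$ are chosen to make the integrals over the gaps vanish. In particular, $\F$ is admissible and $M_\F$ extends continuously by zero to $\F$.

\begin{lemma}\label{lemApprox}
Let $\F$ be closed and bounded below, and consider the finite gap sets
\[
\F_n=\{\lambda\in\bbR\mid\dist(\lambda,\F)\le1/n\}\cup[n,\infty).
\]
Then $\F$ is admissible if and only if $\sup_na_{\F_n}<\infty$, and in that case $a_{\F_n}\to a_\F$.
\end{lemma}

\begin{proof}
Translate so that all the sets lie in $[0,\infty)$. By \eqref{monotone}, $M_{\F_n}$ and $a_{\F_n}$ increase with $n$, and $a_{\F_n}\le a_\F$ if $\F$ is admissible. Suppose that $a_{\F_n}\to a<\infty$. By \eqref{herglotz}, $k\le M_{\F_n}(-k^2)\le k+\frac a{2k}$ for $k>0$. By Harnack's theorem, $M_{\F_n}$ converges to a positive harmonic function on $\bbC\setminus\F$ with the same bounds. Lemma~\ref{lemCriterion} shows that $\F$ is admissible and $a_\F\le a$.
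\end{proof}

We denote the Green function of $\bbH$ and the Green potential of a measure $\nu$ by
\[
g(k,w)=\log\left|\frac{k+\bar w}{k-w}\right|=\frac12\log\left(1+\frac{4\Re k\Re w}{|k-w|^2}\right),\qquad g_\nu(k)=\int g(k,w)\,d\nu(w).
\]

\begin{lemma}\label{lemNu}
Let $\F=K\cup[\Lambda,\infty)$ be a finite gap set. There is a positive measure $\nu$ on the set $K'=\{\sqrt{\Lambda-\lambda}\mid\lambda\in K\}$ such that $\nu(I)\le C_\F|I|^{1/2}$ for all intervals $I$, and
\begin{equation}\label{nu}
M_\F(\Lambda-k^2)=\Re k-g_\nu(k),\quad k\in\bbH,\qquad\int\kappa\,d\nu(\kappa)=\frac{\Lambda-a_\F}4.
\end{equation}
If $\emptyset\ne K\subset[0,\Lambda/2]$, then
\begin{equation}\label{capbound}
\Lambda-a_\F\le\frac{4\Lambda}{\log(2\Lambda/\capa K)}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{finitegap}, the function $\Re k-M_\F(\Lambda-k^2)$ is superharmonic on $\bbH$, harmonic off $K'$, and tends to zero on $i\bbR$ and at $\infty$. So it is the Green potential of its Riesz measure $\nu$. Again by \eqref{finitegap}, $\nu$ has a density whose only singularities are inverse square roots at the endpoints of $K'$. Comparing $g(k,\kappa)=2\kappa/k+O(k^{-3})$, $k\to+\infty$, with \eqref{expansion} gives the second identity in \eqref{nu}.

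Let $K\subset[0,\Lambda/2]$. If $\kappa,\kappa'\in K'$ correspond to $\lambda,\lambda'\in K$, then
\[
g(\kappa,\kappa')=\log\frac{(\kappa+\kappa')^2}{|\lambda-\lambda'|}\ge\log\frac{2\Lambda}{|\lambda-\lambda'|}.
\]
Since $g_\nu(\kappa)=\kappa\le\sqrt\Lambda$ on $K'$, the definition of capacity gives
\[
\int\kappa\,d\nu=\iint g\,d\nu\,d\nu\ge\nu(K')^2\log\frac{2\Lambda}{\capa K}\ge\frac1\Lambda\Big(\int\kappa\,d\nu\Big)^2\log\frac{2\Lambda}{\capa K},
\]
which is \eqref{capbound}.
\end{proof}

\begin{lemma}\label{lemSchur}
Let $S$ be analytic on $\bbH$ with $|S|\le1$ and $S(k)=1-m/k+o(1/k)$ as $k\to+\infty$, where $m\in\bbR$. Let $w_j$ be its zeros and $u=-\log|S|$. There is a positive measure $\tau$ such that
\begin{equation}\label{riesz}
u(k)=\sum_jg(k,w_j)+\int\frac{\Re k}{|k-it|^2}\,d\tau(t),\qquad2\sum_j\Re w_j+\tau(\bbR)\le m.
\end{equation}
For any measure $\nu$ from Lemma~\ref{lemNu}, $\int u\,d\nu\le m/2$.
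\end{lemma}

\begin{proof}
The formula for $u$ is the canonical factorization of a bounded analytic function. It has no term proportional to $\Re k$ because $u(k)\to0$ as $k\to+\infty$. Multiplying it by $k$ and applying Fatou's lemma as $k\to+\infty$ gives the inequality in \eqref{riesz}.

By \eqref{nu}, $g_\nu(w)\le\Re w$ on $\bbH$. Dividing by $\Re w$ and letting $w\to it$ gives $\int\frac{2\kappa}{|\kappa-it|^2}\,d\nu(\kappa)\le1$. Therefore $\int u\,d\nu\le\sum_j\Re w_j+\frac12\tau(\bbR)\le m/2$.
\end{proof}

\section{Asymptotic behavior of the transmission matrix}\label{secTrans}

In this section, $h$ is any operator of the form \eqref{defh} with $\dim\cH<\infty$, where $B$ is integrable, Hermitian, supported in $[0,L]$, and $B\ge-\Lambda$ for some $\Lambda>0$. It is essential that the constants $C$ below do not depend on $\dim\cH$, $L$ or $B$.

For $k\ne0$, the matrix Jost solution of $-Y''+BY=-k^2Y$ is determined by
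\[
e^{kx}Y(x)=I+\int_x^\infty\frac{1-e^{-2k(x'-x)}}{2k}B(x')e^{kx'}Y(x')\,dx'.
\]
It equals $e^{-kx}I$ for $x\ge L$. For $x\le0$ it has the form $e^{-kx}A(k)+e^{kx}A_1(k)$, where $kA(k)$ is entire and
\begin{equation}\label{jost}
A(k)=I+\frac1{2k}\int_0^LB(x)e^{kx}Y(x)\,dx=I+\frac1{2k}\int_0^LB(x)\,dx+O(|k|^{-2})
\end{equation}
as $k\to\infty$ in $\overline\bbH$, for fixed $B$. The transmission matrix is the meromorphic function $T(k)=A(k)^{-1}$. For $k\in i\bbR\setminus\{0\}$, constancy of $Y^*Y'-(Y')^*Y$ gives $A^*A=I+A_1^*A_1$, so
\begin{equation}\label{contraction}
\|T(k)\|\le1,\qquad k\in i\bbR\setminus\{0\}.
\end{equation}

For $k\in\bbH\setminus\{\kappa_1,\dots,\kappa_J\}$, let $G(x,x')$ be the integral kernel of $(h+k^2)^{-1}$. The function equal to $\frac1{2k}Y(x)T(k)$ for $x\ge0$ and to $\frac1{2k}e^{kx}Y(0)T(k)$ for $x\le0$ decays at $\pm\infty$, and its derivative jumps by $-I$ at $0$. It is therefore $G(x,0)$, and
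\begin{equation}\label{TG}
T(k)=2ke^{kL}G(L,0).
\end{equation}

Fix an orthogonal projection $\Pi$ on $\cH$ of rank $\ell$, and define
\[
f(k)=\det\big(\Pi T(k)\Pi\big|_{\operatorname{Ran}\Pi}\big),\qquad S(k)=f(k)\prod_{j=1}^J\frac{k-\kappa_j}{k+\kappa_j},\qquad u=-\log|S|.
\]

\begin{lemma}\label{lemS}
The function $S$ obeys the hypotheses of Lemma~\ref{lemSchur} with
\begin{equation}\label{mass}
m=2\sum_{j=1}^J\kappa_j+\frac12\int_0^L\tr(\Pi B(x))\,dx.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{TG}, the only singularities of $T$ in $\bbH$ are at most simple poles at the points $\kappa_j$, and the rank of each residue is at most the multiplicity of the eigenvalue. The order of the pole of $f$ is at most that rank, so $S$ is analytic on $\bbH$. It is meromorphic on $\bbC$, and \eqref{contraction} gives $|S|\le1$ on $i\bbR\setminus\{0\}$; in particular there is no pole at $0$. By \eqref{jost}, $S(k)=1-m/k+O(|k|^{-2})$ in $\overline\bbH$. The maximum principle gives $|S|\le1$ on $\bbH$.
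\end{proof}

\begin{theorem}\label{thmFinite}
Let $\F=K\cup[\Lambda,\infty)$ be a finite gap set and let $\nu$ be as in Lemma~\ref{lemNu}. With a constant $C$ depending only on $\F$,
\begin{equation}\label{screening}
\sum_{j=1}^Jg_\nu(\kappa_j)\le\frac{\ell L}4(\Lambda-a_\F)+C\ell\log(2+J)+\int u\,d\nu,
\end{equation}
and
\begin{equation}\label{finitevolume}
\sum_{j=1}^JM_\F(\Lambda-\kappa_j^2)\ge\frac14\int_0^L\tr\big(\Pi(a_\F-\Lambda-B(x))\big)\,dx-C\ell\log(2+J).
\end{equation}
\end{theorem}

\begin{proof}
Since $h+\Lambda+1\ge-\frac{d^2}{dx^2}+1$, the operator $(h+\Lambda+1)^{-1/2}$ followed by evaluation at a point has norm at most $1$. For $\kappa\in K'$ different from all $\kappa_j$, \eqref{TG} and the spectral theorem therefore give
\[
\|T(\kappa)\|\le2\kappa e^{\kappa L}\sup_{\lambda\in\sigma(h)}\frac{\lambda+\Lambda+1}{|\lambda+\kappa^2|}\le\frac{Ce^{\kappa L}}{\varepsilon(\kappa)},\qquad\varepsilon(\kappa)=\min\big(1,\min_j|\kappa-\kappa_j|\big).
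\]
The bound $\nu(I)\le C|I|^{1/2}$ implies
\[
\int\log\frac1\varepsilon\,d\nu=\int_0^\infty\nu(\{\varepsilon<e^{-t}\})\,dt\le C\int_0^\infty\min(1,Je^{-t/2})\,dt\le C\log(2+J).
\]
Since $|f|\le\|T\|^\ell$, we obtain $\int\log|f|\,d\nu\le\ell L\int\kappa\,d\nu+C\ell\log(2+J)$. Now integrate the identity
\begin{equation}\label{fSg}
\sum_{j=1}^Jg(k,\kappa_j)=\log|f(k)|+u(k)
\end{equation}
against $\nu$ and use \eqref{nu}. This gives \eqref{screening}.

By Lemmas~\ref{lemSchur} and \ref{lemS}, $\int u\,d\nu\le\sum_j\kappa_j+\frac14\int\tr(\Pi B)$. Inserting this in \eqref{screening} and using $\kappa_j-g_\nu(\kappa_j)=M_\F(\Lambda-\kappa_j^2)$ gives \eqref{finitevolume}.
\end{proof}

\section{Subsequential limits}\label{secLimits}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
First let $\F=K\cup[\Lambda,\infty)$ be a finite gap set. We may assume $a_\F>v$, and then $\Lambda\ge a_\F>0$. Apply \eqref{finitevolume} to the operators from Lemma~\ref{lemLeads}, with $\Pi$ the projection onto the frequencies $|p|^2<a_\F-v$. Plane waves have constant modulus, so
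\[
\int_0^L\tr\big(\Pi(a_\F-\Lambda-B(x))\big)\,dx=rL\sum_{|p|^2<a_\F-v}(a_\F-v_Q-|p|^2).
\]
Since $\ell=O(L^{d-1})$ and $J=O(L^d)$, the error term in \eqref{finitevolume} is $O(L^{d-1}\log L)$. Dividing by $L^d$ and passing to the limit gives
\[
\int M_\F\,dN\ge\frac r4\int_{\bbR^{d-1}}(a_\F-v-|p|^2)_+\frac{dp}{(2\pi)^{d-1}}=rc_d(a_\F-v)^{\frac{d+1}2},
\]
where we used $\frac1{2\pi}\int(\mu-\xi^2)_+^{1/2}\,d\xi=\frac14\mu_+$.

For a general admissible set, apply this to the sets $\F_n$ from Lemma~\ref{lemApprox}. The functions $M_{\F_n}$ vanish on $\F$ and are at most $M_\F$ elsewhere, and $a_{\F_n}\to a_\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmThick}]
Let $\F_n$ be the sets from Lemma~\ref{lemApprox} for $\F=\supp N$. The left side of \eqref{main} vanishes for $\F_n$, so $a_{\F_n}\le v$. Thus $\supp N$ is admissible and $a_{\supp N}\le v$. The claims about $\E$ follow from Lemma~\ref{lemSupport} and \eqref{monotone}.
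\end{proof}

If $X$ is compact and polar, then $\Re\sqrt{\Lambda-z}$ has the defining properties of the Martin function of $X\cup[\Lambda,\infty)$. So this set is admissible, and
\begin{equation}\label{addpolar}
M_{X\cup[\Lambda,\infty)}(z)=\Re\sqrt{\Lambda-z},\qquad a_{X\cup[\Lambda,\infty)}=\Lambda.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{corGaps}]
If $\E\cap(-\infty,\lambda]$ is polar, then \eqref{addpolar} and \eqref{monotone} give $\lambda\le a_\E\le v$.

For the second claim, let $\F=\E-E_0$, $s_j=\sqrt{\alpha_j-E_0}$ and $t_j=\sqrt{\beta_j-E_0}$. By \cite[Lemma 3.3]{EGL}, $M_\F(z^2)$ majorizes the normalized symmetric Martin function of $\bbR\setminus(s_j,t_j)$, which is $\Re\sqrt{(z-s_j)(t_j-z)}$. On the intervals $\pm(s_j,t_j)$, the measure in \eqref{herglotz} has density $\frac1\pi M_\F(t^2)$. Hence
\[
\frac{v-E_0}2\ge\frac{a_\F}2\ge\frac2\pi\sum_j\int_{s_j}^{t_j}\sqrt{(t-s_j)(t_j-t)}\,dt=\frac14\sum_j(t_j-s_j)^2.\qedhere
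\]
\end{proof}

For the local results we need to know that \eqref{main} is nearly an equality for distant half-lines. Let $N_0$ be the density of states of the constant potential $vI$, and define
\[
D(\Lambda)=\int(\Lambda-\lambda)_+^{1/2}\,d(N-N_0)(\lambda)=\int(\Lambda-\lambda)_+^{1/2}\,dN(\lambda)-rc_d(\Lambda-v)_+^{\frac{d+1}2}.
\]
By Theorem~\ref{thmMain}, $D\ge0$.

\begin{lemma}\label{lemDeficit}
For every $t>0$, with $\delta(t)$ as in \eqref{heat},
\begin{equation}\label{laplace}
\frac{t^{3/2}}{\Gamma(3/2)}\int_0^\infty e^{-t\Lambda}D(\Lambda)\,d\Lambda\le\frac{\delta(t)}{(4\pi t)^{d/2}}.
\end{equation}
In particular, there is $\Lambda\in[1/t,2/t]$ with $D(\Lambda)\le C_d\,t^{-\frac{d+1}2}\delta(t)$.
\end{lemma}

\begin{proof}
By Tonelli's theorem, the left side equals $\int e^{-t\lambda}\,dN-r(4\pi t)^{-d/2}e^{-tv}$. The Dirichlet heat kernel is at most $(4\pi t)^{-d/2}$, so the Golden--Thompson inequality \cite[Chapter 8]{SimonTrace} gives
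\[
\tr e^{-tH_Q}\le(4\pi t)^{-d/2}\int_Q\tr e^{-tV}.
\]
For unbounded $V$, apply it to $\min(V,c)\le V$ and let $c\to\infty$. Since $\int e^{-t\lambda}\,dN\le\liminf\int e^{-t\lambda}\,dN_{Q_n}$, we obtain \eqref{laplace}. The last claim follows because $D\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmAllDim}, and of Theorem~\ref{thmPolar} for $d\le3$]
By inner regularity we may assume that $X$ is compact. Theorem~\ref{thmMain} and \eqref{addpolar} give
\[
\int_X(\Lambda-\lambda)_+^{1/2}\,dN(\lambda)\le D(\Lambda)
\]
for every $\Lambda$. Inserting this in \eqref{laplace} proves \eqref{heat}. For $s\ge0$, Taylor's formula gives $e^{-ts}-e^{-tv}\le-te^{-tv}(s-v)+\frac{t^2}2(s-v)^2$, so
\begin{equation}\label{variance}
\delta(t)\le\frac{t^2}2\liminf_{n\to\infty}\frac1{|Q_n|}\int_{Q_n}\tr(V-vI)^2.
\end{equation}
Taking $t=1/\lambda$ in \eqref{heat} proves \eqref{polarcount}. If $d\le3$ and $V$ is bounded, letting $\lambda\to\infty$ gives $N(X)=0$.
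\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmQuant}]
Capacity is continuous along decreasing sequences of compact sets, so we may assume that $K$ is a finite union of nondegenerate intervals in $[0,\lambda_0+1]$. The inequalities $e^{-tv}\ge1-tv$ and $e^{-s}-1+s\le s^p$, $s\ge0$, give $\delta(t)\le C_0t^p$.

Let $t\le t_0=1/(2\lambda_0+2)$, take $\Lambda\in[1/t,2/t]$ from Lemma~\ref{lemDeficit}, and set $\F=K\cup[\Lambda,\infty)$. Since $M_\F(\lambda)\le(\Lambda-\lambda)_+^{1/2}$, Theorem~\ref{thmMain} implies
\[
\int_K(\Lambda-\lambda)^{1/2}\,dN\le D(\Lambda)+rc_d\Big((\Lambda-v)_+^{\frac{d+1}2}-(a_\F-v)_+^{\frac{d+1}2}\Big)\le D(\Lambda)+C\Lambda^{\frac{d-1}2}(\Lambda-a_\F).
\]
We have $K\subset[0,\Lambda/2]$ and $2\Lambda\ge1$, so \eqref{capbound} gives
\[
N(K)\le Ct^{-d/2}\left(t^p+\frac1{\log(1/\capa K)}\right).
\]
Choose $t=t_0\big(\log2/\log(1/\capa K)\big)^{1/p}$.
\end{proof}

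\begin{proof}[Proof of Corollary~\ref{corDirac}]
We have $\cD_\Phi^2=-\Delta+V$ with the bounded Hermitian potential $V=\Phi^2-i\sum_j\gamma_j\partial_j\Phi$. By anticommutation, $\tr V=\tr\Phi^2$. Let $\F=\sigma_\ess(\cD_\Phi^2)$, so that $\E=\{t\in\bbR\mid t^2\in\F\}$. By Theorem~\ref{thmThick}, applied after a shift in energy, $\F$ is admissible and $a_\F\le\liminf v_Q$. The symmetric Martin function of $\E$ is $M_\F(z^2)$, and \eqref{expansion} becomes the stated expansion with $b_\E=a_\F$. The last claim is Theorem~\ref{thmPolar}.
\end{proof}

\section{Ergodic potentials and weak convergence}\label{secErgodic}

From now on $d=4$, $r=1$ and $0\le V\le V_{\max}$. Here \eqref{polarcount} only bounds the mass of a polar set by a multiple of the variance of $V$. To do better we need information about the Fourier transform of $V$.

\begin{lemma}\label{lemErgodic}
It suffices to prove Theorem~\ref{thmPolar} when $V$ is a typical realization of an ergodic potential and $N=\lim_{L\to\infty}N_{(0,L)^4}$. This measure does not change if the ergodic potential is rotated.
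\end{lemma}

\begin{proof}
Let $\cV$ be the set of potentials with $0\le V\le V_{\max}$, in the weak-$*$ topology of $L^\infty$. It is compact and metrizable, and translations act continuously on it. Let $\vartheta_t(V)=e^{-tH_V}(0,0)$. By the Feynman--Kac formula, $\vartheta_t(V)$ is $(4\pi t)^{-2}$ times the expectation of $\exp(-\int_0^tV)$ along a Brownian bridge from $0$ to $0$. The exponential series converges uniformly on $\cV$, and its $j$th term is the integral of $V(x_1)\cdots V(x_j)$ against an integrable kernel. So $\vartheta_t$ is continuous on $\cV$. It is also rotation invariant. The same formula gives, uniformly on $\cV$,
\begin{equation}\label{FK}
\int e^{-t\lambda}\,dN_Q=\frac1{|Q|}\int_Q\vartheta_t(V(\cdot+x))\,dx+O(1/L).
\end{equation}

Let $N=\lim N_{Q_n}$. Along a subsequence, the measures $|Q_n|^{-1}\int_{Q_n}\delta_{V(\cdot+x)}\,dx$ converge to a translation invariant probability measure $\bbP$ on $\cV$, and $N$ has Laplace transform $\int\vartheta_t\,d\bbP$. If $\bbP'$ is ergodic, \eqref{FK} and the ergodic theorem show that $N_{(0,L)^4}$ converges $\bbP'$-almost surely to a measure $N_{\bbP'}$ with Laplace transform $\int\vartheta_t\,d\bbP'$. By the ergodic decomposition of $\bbP$ and uniqueness of Laplace transforms, $N$ is an average of such measures $N_{\bbP'}$. Both claims follow.
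\end{proof}

So let $V$ be ergodic with mean $v$. Its covariance is the Fourier transform of a finite positive measure $\sigma$, and $\sigma(\{0\})=0$ by ergodicity. Write the frequency variable as $(\eta,q)\in\bbR\times\bbR^3$. By Fubini's theorem, after almost any rotation,
\begin{equation}\label{generic}
\sigma(\{\eta=0\})=\sigma(\{q=0\})=0,
\end{equation}
and we assume this. Regard $U=(V-v)\chi_{(0,L)^4}$ as a function on $\bbR\times\bbT$, expand it as $U(x,y)=\sum_qU_q(x)e^{iq\cdot y}$, and define a measure on $\bbR\times\bbR^3$ by
\[
d\sigma_L=\frac1{2\pi L}\sum_{q\in\frac{2\pi}L\bbZ^3}|\widehat U_q(\eta)|^2\,d\eta\otimes\delta_q,\qquad\widehat U_q(\eta)=\int U_q(x)e^{-i\eta x}\,dx.
\]
The Fourier transform of $\sigma_L$ is the autocorrelation of $U$ divided by $L^4$. By the ergodic theorem and Fubini's theorem, it almost surely converges to the covariance at the origin and at almost every point, and it is uniformly bounded. Hence $\sigma_L\to\sigma$ weakly. We fix a realization for which this holds, and for which $N_{(0,L)^4}\to N$ and $v_{(0,L)^4}\to v$. Below, $L$ runs through the integers.

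\section{The transmission matrix, revisited}\label{secFour}

Write $\Lambda=v+P^2$. By Lemma~\ref{lemDeficit} and \eqref{variance}, there is a sequence of values $P\to\infty$ with $D(\Lambda)\le CP$. We only consider large $P$ from this sequence. Take the operators $h$ from Lemma~\ref{lemLeads}, let $\Pi$ be the projection onto the frequencies $|p|<P$, and define $f,S,u,m$ as in Section~\ref{secTrans}. By \eqref{mass} and the computation in the proof of Theorem~\ref{thmMain},
\begin{equation}\label{mlimit}
\lim_{L\to\infty}L^{-4}m=2D(\Lambda)\le CP.
\end{equation}
Energies of order $1$ correspond to $k$ near $P$, and we will show that $S$ has few zeros there.

\begin{theorem}\label{thmZeros}
Let $Z$ be the number of zeros of $S$ in the disk $|k-P|\le P/2$. Then
\[
\lim_{P\to\infty}\limsup_{L\to\infty}L^{-4}Z=0.
\]
\end{theorem}

In this section, $C$ depends only on $V_{\max}$ unless a subscript says otherwise. The symbols $O$ and $o$ refer to $L\to\infty$ with the other parameters fixed, locally uniformly in $k$. We write $\|\cdot\|_j$ for Schatten norms and use \cite{SimonTrace} for facts about them and about determinants.

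We first find a regularized determinant with the same zeros as $S$. Fix $\rho\in(0,1)$ and set
\[
b_p=\begin{cases}\min(|p|^2-P^2,-\rho),&|p|<P,\\\max(|p|^2-P^2,\rho),&|p|\ge P,\end{cases}\qquad\beta_p=|p|^2-P^2-b_p.
\]
Then $|\beta_p|\le\rho$ and $L^{-3}\sum_p|\beta_p|\le C\rho^2P+o(1)$. Let $\chi$ now denote the indicator function of $(0,L)$. We have $B=B_0+W$, where $B_0=\chi\operatorname{diag}(b_p)$ and $W=U+\chi\operatorname{diag}(\beta_p)$, with $U$ compressed to $\cH$. Note that $\|W\|\le C$.

Let $h_0,G_0,f_0$ be the objects of Section~\ref{secTrans} for $B_0$. The kernel $G_0$ is diagonal. Put $\omega=\omega_p=\sqrt{k^2+b_p}$ with $\Re\omega\ge0$, and $\theta=\frac{\omega-k}{\omega+k}$. The entries of $G_0$ are symmetric in $x,x'$, and for $0\le x'\le x\le L$ they are
\begin{equation}\label{Gp}
G_p(x,x')=\frac{(e^{-\omega x}+\theta e^{-\omega(2L-x)})(e^{\omega x'}+\theta e^{-\omega x'})}{2\omega(1-\theta^2e^{-2\omega L})}.
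\end{equation}
Let $R=R_-+R_+$ be the operator on $L^2((0,L),\cH)$ with kernel $G_0$, where $R_-=\Pi R$. Let $\tilde R=\tilde R_-+R_+$, where $\tilde R_-$ acts in the channels $|p|<P$ by the kernels
\begin{equation}\label{volterra}
G_p(x,x')-\frac{G_p(x,0)G_p(L,x')}{G_p(L,0)}=\begin{cases}\omega^{-1}\sinh\omega(x-x'),&x<x',\\0,&x\ge x'.\end{cases}
\end{equation}
Both $R$ and $\tilde R$ are trace class. The channels $|p|\ge P$ of $h_0$ have no negative spectrum, so $\tilde R$ is analytic in $k\in\bbH$. Define the analytic function
\[
\Psi(k)={\det}_3(I+\tilde RW),\qquad\text{where}\quad{\det}_3(I+Y)=\det(I+Y)\,e^{-\tr Y+\frac12\tr Y^2}.
\]

\begin{lemma}\label{lemDet}
We have
\begin{equation}\label{detidentity}
f\det(I+RW)=f_0\det(I+\tilde RW),
\end{equation}
and $\Psi$ and $S$ have the same zeros in $\bbH$, with multiplicities.
\end{lemma}

\begin{proof}
By the resolvent identity,
\[
G(L,0)=G_0(L,0)-G_0(L,\cdot)W(I+RW)^{-1}G_0(\cdot,0).
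\]
On the other hand, $R-\tilde R=G_0(\cdot,0)\,\Pi\,G_0(L,0)^{-1}G_0(L,\cdot)$ factors through $\operatorname{Ran}\Pi$. Since $\det(I-Y_1Y_2)=\det(I-Y_2Y_1)$, the quotient $\det(I+\tilde RW)/\det(I+RW)$ is the determinant of $G_0(L,0)^{-1}\Pi G(L,0)\Pi$ on $\operatorname{Ran}\Pi$. By \eqref{TG} this is $f/f_0$.

The order of the perturbation determinant $\det(I+RW)$ at $k\in\bbH$ is the multiplicity of $-k^2$ as an eigenvalue of $h$, minus its multiplicity for $h_0$. The function $f_0$ is a product of scalar transmission coefficients, so it has no zeros in $\bbH$, and its poles correspond exactly to the negative eigenvalues of $h_0$. Comparing orders in \eqref{detidentity} proves the second claim.
\end{proof}

\begin{lemma}\label{lemUpper}
For every compact $\cK\subset\bbH$,
\[
\limsup_{P\to\infty}\limsup_{L\to\infty}L^{-4}\sup_{k\in P\cK}\log|\Psi(k)|\le C_\cK\,\rho^{1/2}.
\]
\end{lemma}

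\begin{proof}
For $k\in\bbH$ we have $\Re\omega_p<\Re k$ if $b_p<0$. If $b_p>0$, then $|\theta|<1$ and $\Re\omega_p-\Re k\ge c(1+|p|)$, where $c>0$ is independent of $p$ and $L$. In the latter case, \eqref{Gp} gives
\[
G_p(x,x')-\frac{e^{-\omega|x-x'|}}{2\omega}=\frac{\theta e^{-\omega(x+x')}+\theta e^{-\omega(2L-x-x')}+2\theta^2e^{-2\omega L}\cosh\omega(x-x')}{2\omega(1-\theta^2e^{-2\omega L})}.
\]
After multiplication by $e^{k(x-x')}$, the right side has norm $O((1+|p|)^{-2})$ in $L^2((0,L)^2)$. After the same multiplication, $\frac1{2\omega}e^{-\omega|x-x'|}$ for $b_p>0$ and \eqref{volterra} for $b_p<0$ become integrable convolution kernels, and in both cases the Fourier transform is $1/a$, where
\[
a(\xi,p)=\xi^2+2ik\xi+b_p.
\]
Treating functions of $(\xi,p)$ as Fourier multipliers, we have shown that
\begin{equation}\label{conjugated}
e^{kx}\tilde Re^{-kx}=\chi a^{-1}\chi+\cE,\qquad\Pi\cE=0,\quad\|\cE\|=O(1),\quad\|\cE\|_2^2=O(L^3).
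\end{equation}

Let $k\in P\cK$. Since $\Im a=2\xi\Re k$, we have $P|\xi|\le C_\cK|a|$, and therefore also $|\xi^2+b_p|\le C_\cK|a|$. Since $b_p\ge-P^2$, considering the cases $|\xi|\le2P$ and $|\xi|>2P$ gives
\[
C_\cK|a|\ge\alpha:=\xi^2+P|\xi|+|b_p|\ge\rho.
\]
On the set $\{\alpha\le t\}\subset\bbR^4$ we have $|\xi|\le\min(t/P,\sqrt t)$ and $\big||p|^2-P^2\big|\le t$. So its volume is at most $Ct^2$, uniformly in $P$; this is where $d=4$ matters. Consequently $\int_{\alpha\ge t}\alpha^{-3}\,d\xi\,dp\le C/t$. We combine this with the Kato--Seiler--Simon inequality
\[
\|\chi\phi\|_j^j\le\frac L{2\pi}\sum_p\int|\phi(\xi,p)|^j\,d\xi,\qquad j=2,3,
\]
in which the sum over $p$ is a Riemann sum. For large $L$ it gives $\|\chi\alpha^{-1}\|_3^3\le CL^4/\rho$.

Let $Y=e^{kx}\tilde RWe^{-kx}$, with eigenvalues $y_j$. The bound $|(1+y)e^{-y+y^2/2}|\le e^{C|y|^3}$ and Weyl's inequality give
\[
\log|\Psi(k)|\le C\sum_j|y_j|^3\le C\|Y^2\|_{3/2}^{3/2}.
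\]
By \eqref{conjugated}, $\|\cE\|_3=O(L)$. So H\"older's inequality gives
\[
\|Y^2\|_{3/2}\le C_\cK\|\alpha^{-1}W\alpha^{-1}\|_{3/2}+O(L^{7/3}).
\]
The part $\chi\operatorname{diag}(\beta_p)$ of $W$ contributes at most $\rho\|\chi\alpha^{-1}\|_3^2\le C\rho^{1/3}L^{8/3}$ to the last norm. It remains to show that
\begin{equation}\label{Usmall}
\lim_{P\to\infty}\limsup_{L\to\infty}L^{-8/3}\|\alpha^{-1}U\alpha^{-1}\|_{3/2}=0.
\end{equation}

Fix $t>1$ and let $\phi=\alpha^{-1}\chi_{\{\alpha<t\}}$. For large $L$, H\"older's inequality gives
\[
\|\alpha^{-1}U\alpha^{-1}-\phi U\phi\|_{3/2}\le C(\rho t)^{-1/3}L^{8/3},\qquad\|\phi U\phi\|_1\le C\|\chi\phi\|_2^2\le C_{\rho,t}L^4.
\]
Since $\phi\le1/\rho$, and $\phi$ vanishes for $|\xi|>t/P$,
\[
\|\phi U\phi\|_2^2\le\sum_{p,p'}\iint\phi(\xi,p)^2\,|\widehat U_{p-p'}(\xi-\xi')|^2\,\phi(\xi',p')^2\,\frac{d\xi\,d\xi'}{(2\pi)^2}\le C_{\rho,t}L^4\sigma_L(\{|\eta|\le2t/P\}).
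\]
By weak convergence and \eqref{generic}, the last factor tends to zero as $L\to\infty$ and then $P\to\infty$. Using $\|\cdot\|_{3/2}^{3/2}\le\|\cdot\|_1^{1/2}\|\cdot\|_2$ and finally letting $t\to\infty$ proves \eqref{Usmall}.
\end{proof}

Next we bound $\Psi$ from below far out on the real axis. For $s_0\ge2$, define
\[
\gamma(s_0)=s_0^{-2}+\int\min\Big(1,\frac{|q|}{s_0|\eta|}\Big)\,d\sigma(\eta,q),
\]
where the integrand is $1$ for $\eta=0$. By \eqref{generic}, $\gamma(s_0)\to0$ as $s_0\to\infty$.

\begin{lemma}\label{lemLower}
Uniformly for $k=sP$ with $s_0\le s\le s_0^2$,
\[
L^{-4}\log|\Psi(k)|\ge L^{-4}\Big(\frac mk-u(k)\Big)-C\Big(\frac{\gamma(s_0)}s+\rho^2+P^{-2}\Big)-o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{volterra}, $\tilde R_-W$ is a Volterra operator, so it and its square have trace zero. Hence \eqref{detidentity} gives
\begin{equation}\label{fiveterms}
\begin{split}
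\log|\Psi|={}&\log|f/f_0|+\log|{\det}_3(I+RW)|+\Re\tr(R_-W)\\
&-\Re\tr\big(R_-W(\tfrac12R_-+R_+)W\big)+\Re\tr(\tilde R_-WR_+W).
\end{split}
\end{equation}

\emph{The first term.} By \eqref{TG} and \eqref{Gp}, $\log f_0=L\sum_{|p|<P}(k-\omega_p)+O(L^3)$. Replacing $b_p$ by $|p|^2-P^2$ changes $\omega_p$ by at most $|\beta_p|/k$. For $0\le\mu<k^2$, differentiation in $\mu$ verifies that
\[
k-\sqrt{k^2-\mu}=\frac1{2\pi}\int_{\xi^2<\mu}g\big(k,\sqrt{\mu-\xi^2}\big)\,d\xi.
\]
We use this with $\mu=P^2-|p|^2$. Together with \eqref{fSg} and Lemma~\ref{lemLeads}, it gives
\[
L^{-4}\big(\log|f/f_0|+u\big)\ge\int_{[0,\Lambda)}g\big(k,\sqrt{\Lambda-\lambda}\big)\,d(N-N_0)(\lambda)-C\rho^2-o(1).
\]
Expand $g(k,\kappa)=\sum_{j\ge0}\frac2{2j+1}(\kappa/k)^{2j+1}$, which is possible since $k>\sqrt\Lambda$. Integrating the inequality $D\ge0$ repeatedly shows that $\int(\Lambda-\lambda)_+^{j+1/2}\,d(N-N_0)\ge0$ for all $j$. So the integral above is at least $2D(\Lambda)/k$, which equals $L^{-4}m/k+o(1)$ by \eqref{mlimit}.

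\emph{The next three terms.} Since $k\ge2P$, we have $\omega_p^2\ge(|p|^2+k^2)/2$. In each channel, $R$ is the inverse of $-\frac{d^2}{dx^2}+\omega_p^2$ on $(0,L)$ with Robin boundary conditions of parameter $k>0$. It is therefore positive and bounded above by the corresponding Neumann inverse. Thus $\|R\|\le2k^{-2}$ and $L^{-4}\|R\|_3^3\le Ck^{-2}+o(1)$. For large $P$ we have $\|RW\|\le1/2$, so
\[
L^{-4}\big|\log{\det}_3(I+RW)\big|\le CP^{-2}+o(1).
\]
For $|p|<P$ we have $k^2+\chi b_p\ge\omega_p^2$ on $\bbR$, so $0<G_p(x,x)\le\frac1{2\omega_p}\le\frac1k$. The diagonal entries of $W(x)$ are $\beta_p+U_0(x)$, and $L^{-1}\int U_0^2=\sigma_L(\{q=0\})\to0$ by \eqref{generic}. Hence
\[
L^{-4}|\tr(R_-W)|\le C\rho^2+o(1).
\]
Moreover, $\|R_-\|_1=\tr R_-\le\ell L/k$, so the fourth term in \eqref{fiveterms} has modulus at most $C\ell Lk^{-3}\le CL^4s^{-3}$.

\emph{The last term.} We conjugate by $e^{kx}$ and use \eqref{conjugated}. Since $\|\Pi\chi a^{-1}\|_2=O(L^2)$, the contribution of $\cE$ is $O(L^{7/2})$. What remains is a sum over pairs $p$, $p'=p+q$ with $|p|<P\le|p'|$, to which the diagonal part of $W$ does not contribute. The summand is
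\[
-\iint_{x<x'}\frac{\sinh\omega_p(x'-x)}{\omega_p}\,\frac{e^{-\omega_{p'}(x'-x)}}{2\omega_{p'}}\,U_q(x)\overline{U_q(x')}\,dx\,dx'=-\frac1{2\pi}\int\frac{|\widehat U_q(\eta)|^2\,d\eta}{2\omega_{p'}\big((\omega_{p'}+i\eta)^2-\omega_p^2\big)}.
\]
Here $\omega_{p'}\ge k$, and $\omega_{p'}-\omega_p$ is bounded below by a positive constant independent of $L$. So the Riemann sums over $p$ converge uniformly in $(\eta,q)$, and
\[
L^{-4}|\tr(\tilde R_-WR_+W)|\le k^{-2}\int\mathcal I\,d\sigma_L+o(1),\qquad\mathcal I(\eta,q)=\int_{|p|<P\le|p+q|}\frac{dp}{|\omega_{p+q}-\omega_p+i\eta|}.
\]
The region of integration has volume at most $CP^2|q|$, so $\mathcal I\le CP^2|q|/|\eta|$. We claim that also $\mathcal I\le CkP$. If $|q|\ge4P$, this follows from $\omega_{p+q}-\omega_p\ge\sqrt{k^2+8P^2}-k\ge P^2/k$. If $0<|q|<4P$, then
\[
\omega_{p+q}-\omega_p=\frac{b_{p+q}-b_p}{\omega_{p+q}+\omega_p}\ge\frac{|p+q|^2-|p|^2}{Ck}.
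\]
On a plane orthogonal to $q$, the quantity $|p+q|^2-|p|^2$ is a constant $\mu$. The region meets this plane in the set $P^2-\mu\le|p|^2<P^2$, whose area is at most $\pi\mu_+$. Each plane therefore contributes at most $Ck$, and integrating over the planes proves the claim. Altogether,
\[
k^{-2}\,\mathcal I(\eta,q)\le\frac Cs\min\Big(1,\frac{|q|}{s_0|\eta|}\Big).
\]
This minimum is bounded and upper semicontinuous, and $\sigma_L\to\sigma$ weakly. So the last term in \eqref{fiveterms} has modulus at most $L^4(C\gamma(s_0)/s+o(1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmZeros}]
For $k>0$ we have $g(k,w)\le g(k,\Re w)$, and by scaling,
\[
\int_0^\infty\Big(g(k,\Re w)-\frac{2\Re w}k\Big)_+dk=C\Re w.
\]
Hence \eqref{riesz} gives $\int_{s_0P}^{s_0^2P}u(k)\,dk\le m(\log s_0+C)$. Since $\int_{s_0P}^{s_0^2P}dk/k=\log s_0$, there is a point $k=sP$ with $s\in[s_0,s_0^2]$ at which $ku(k)\le m(1+C/\log s_0)$. At this point, Lemma~\ref{lemLower} and \eqref{mlimit} give
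\begin{equation}\label{onepoint}
-L^{-4}\log|\Psi(sP)|\le\frac Cs\Big(\frac1{\log s_0}+\gamma(s_0)\Big)+C(\rho^2+P^{-2})+o(1).
\end{equation}

There is an absolute constant $c>0$ such that $g(s,w)\ge2c/s$ for $s\ge2$ and $|w-1|\le1/2$. Since disks exhaust $\bbH$, we can find a closed disk $\cK\subset\bbH$, depending only on $s_0$, whose Green function at $(s,w)$ is at least $c/s$ for all such $w$ and all $s\in[s_0,s_0^2]$. By the Poisson--Jensen formula and Lemma~\ref{lemDet},
\[
\frac cs\,Z\le\sup_{P\cK}\log|\Psi|-\log|\Psi(sP)|.
\]
Now Lemma~\ref{lemUpper} and \eqref{onepoint} imply
\[
\limsup_{P\to\infty}\limsup_{L\to\infty}L^{-4}Z\le C_{s_0}\rho^{1/2}+C\Big(\frac1{\log s_0}+\gamma(s_0)\Big).
\]
The number $Z$ does not depend on $\rho$ or $s_0$. Let $\rho\to0$ and then $s_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmPolar} for $d=4$]
We may assume that $V$ is as in Section~\ref{secErgodic} and that $X\subset[0,\infty)$ is compact and nonempty. For $\epsilon\in(0,1)$, let $K=\{\lambda\ge0\mid\dist(\lambda,X)\le\epsilon\}$, and let $\nu$ be the measure from Lemma~\ref{lemNu} for $\F=K\cup[\Lambda,\infty)$. For large $P$ and all $\epsilon$, we have $K\subset[0,\Lambda/2]$ and $K'\subset[\frac34P,\frac54P]$.

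We estimate $\int u\,d\nu$ from \eqref{riesz}. A zero $w$ with $|w-P|\le P/2$ contributes $g_\nu(w)\le\Re w\le\frac32P$. For the other zeros, $g(\kappa,w)\le2\kappa\Re w/|\kappa-w|^2\le C\Re w/P$ for $\kappa\in K'$. Likewise, $\kappa/|\kappa-it|^2\le C/P$. Thus
\[
\int u\,d\nu\le\tfrac32PZ+C\nu(K')\,m/P.
\]
Insert this in \eqref{screening}, divide by $L^4$, and let $L\to\infty$. Since $g_\nu\ge0$ everywhere and $g_\nu(\kappa)=\kappa\ge\frac34P$ on $K'$, Lemma~\ref{lemLeads} and \eqref{mlimit} give
\[
\tfrac34P\,N(X)\le CP^3(\Lambda-a_\F)+C\nu(K')+\tfrac32P\limsup_{L\to\infty}L^{-4}Z.
\]
As $\epsilon\to0$ with $P$ fixed, $\capa K\to0$. By \eqref{capbound} and \eqref{nu}, both $\Lambda-a_\F$ and $\nu(K')$ then tend to zero. Hence $N(X)\le2\limsup_{L\to\infty}L^{-4}Z$ for every large $P$ in our sequence, and Theorem~\ref{thmZeros} gives $N(X)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corLocal}]
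If an open interval meets $\supp N$, the intersection has positive $N$-measure, so it is not polar. For the second claim, fix $c,\lambda_0>0$ and consider the Borel set of $\lambda\le\lambda_0$ at which the upper limit exceeds $c$. By the Besicovitch covering lemma and local finiteness of $N$, this set has finite Hausdorff measure for the gauge function $1/\log(1/t)$. Compact sets with this property have zero capacity by a theorem of Erd\H os and Gillis \cite{EG}. So the set is polar, and Theorem~\ref{thmPolar} applies.
\end{proof}

Finally, we note that the anticommutation condition in Corollary~\ref{corDirac} cannot be dropped. In one dimension, the part of $\Phi$ which commutes with $\gamma_1$ can be removed by a gauge transformation, but in the plane it can make the spectrum countable. Take a Hermitian line bundle over $\bbR^2/\bbZ^2$ with a connection of constant nonzero curvature. Its direct sum with the dual bundle is trivial. So there are smooth periodic Hermitian $2\times2$ matrix functions $\mathcal A_1,\mathcal A_2$ such that $-i\nabla-\mathcal A$ is gauge equivalent on $\bbR^2$ to the direct sum of two opposite constant magnetic fields. The spectra of $(-i\nabla-\mathcal A)^2$ and of $\sum_j\gamma_j\otimes(-i\partial_j-\mathcal A_j)$ then consist of Landau levels.

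\begin{thebibliography}{99}

\bibitem{BK} J.~Bourgain and A.~Klein, \emph{Bounds on the density of states for Schr\"odinger operators}, Invent. Math. \textbf{194} (2013), 41--72.

\bibitem{CS1} W.~Craig and B.~Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. \textbf{50} (1983), 551--560.

\bibitem{CS2} W.~Craig and B.~Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{90} (1983), 207--218.

\bibitem{DFG} D.~Damanik, J.~Fillman, and A.~Gorodetski, \emph{Multidimensional almost-periodic Schr\"odinger operators with Cantor spectrum}, Ann. Henri Poincar\'e \textbf{20} (2019), 1393--1402.

\bibitem{EGL} B.~Eichinger, E.~Gwaltney, and M.~Luki\'c, \emph{Stahl--Totik regularity for Dirac operators}, arXiv:2012.12889.

\bibitem{EL} B.~Eichinger and M.~Luki\'c, \emph{Stahl--Totik regularity for continuum Schr\"odinger operators}, arXiv:2001.00875.

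\bibitem{EG} P.~Erd\H os and J.~Gillis, \emph{Note on the transfinite diameter}, J. London Math. Soc. \textbf{12} (1937), 185--192.

\bibitem{Faddeev} L.~D.~Faddeev, \emph{Increasing solutions of the Schr\"odinger equation}, Dokl. Akad. Nauk SSSR \textbf{165} (1965), 514--517.

\bibitem{GGM} V.~Glaser, H.~Grosse, and A.~Martin, \emph{Bounds on the number of eigenvalues of the Schr\"odinger operator}, Comm. Math. Phys. \textbf{59} (1978), 197--212.

\bibitem{HLW} D.~Hundertmark, A.~Laptev, and T.~Weidl, \emph{New bounds on the Lieb--Thirring constants}, Invent. Math. \textbf{140} (2000), 693--704.

\bibitem{JM} R.~Johnson and J.~Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. \textbf{84} (1982), 403--438.

\bibitem{KT} A.~Klein and C.~S.~S.~Tsang, \emph{Local behavior of solutions of the stationary Schr\"odinger equation with singular potentials and bounds on the density of states of Schr\"odinger operators}, arXiv:1408.7111.

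\bibitem{LNS} A.~Laptev, S.~Naboko, and O.~Safronov, \emph{Absolutely continuous spectrum of Schr\"odinger operators with slowly decaying and oscillating potentials}, Comm. Math. Phys. \textbf{253} (2005), 611--631.

\bibitem{LW} A.~Laptev and T.~Weidl, \emph{Sharp Lieb--Thirring inequalities in high dimensions}, Acta Math. \textbf{184} (2000), 87--111.

\bibitem{Ransford} T.~Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem{Schmincke} U.-W.~Schmincke, \emph{On Schr\"odinger's factorization method for Sturm--Liouville operators}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{80} (1978), 67--84.

\bibitem{Simon00} B.~Simon, \emph{Schr\"odinger operators in the twenty-first century}, Mathematical Physics 2000, Imperial College Press, 2000, 283--288.

\bibitem{SimonTrace} B.~Simon, \emph{Trace ideals and their applications}, 2nd ed., American Mathematical Society, 2005.

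\bibitem{Simon07} B.~Simon, \emph{Equilibrium measures and capacities in spectral theory}, Inverse Probl. Imaging \textbf{1} (2007), 713--772.

\bibitem{ST} H.~Stahl and V.~Totik, \emph{General orthogonal polynomials}, Cambridge University Press, 1992.

\bibitem{Thomas} L.~E.~Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973), 335--343.

\end{thebibliography}

\end{document}
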